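\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\bx}{{\mathbf x}}

\title{Finite complete rewriting systems for hyperbolic groups and graphs of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every word hyperbolic group has a finite complete rewriting system. The system can be chosen so that every left hand side has length two. More generally, we construct such systems for all HNN extensions of hyperbolic groups along quasiconvex subgroups. It follows that the fundamental group of any finite graph of hyperbolic groups with quasiconvex edge groups has one after a free factor is added. The method is to store the states of a shortlex automatic structure in the positions of the vertices of a path.
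\end{abstract}

\noindent 2020 Mathematics Subject Classification: 20F67, 20F10, 20E06, 68Q42

\noindent Key words: Complete rewriting system, hyperbolic group, automatic group, normal form, graph of groups, HNN extension

\section{Introduction}\label{sec:intro}

Automatic structures and finite complete rewriting systems are the two standard finite descriptions of a normal form for a group. In an automatic structure, normal forms are recognised and multiplied by finite state automata~\cite{ECHLPT}. In a finite complete rewriting system, any word is brought to normal form by finitely many substitution rules, applied in any order. The two notions have a common generalisation~\cite{BHH}, and a group with a finite complete rewriting system need not be automatic. Whether every automatic group has a finite complete rewriting system is a long-standing question. To our knowledge it has remained open even for the basic examples of automatic groups, the word hyperbolic groups.

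Two classical constructions come close. Dehn's algorithm uses finitely many rules, but it guarantees a unique result only for words that represent the identity. The shortlex automatic structure of a hyperbolic group gives a complete system, but the number of rules may be infinite. Finite complete systems are known for many Coxeter groups~\cite{Hermiller} and 3-manifold groups~\cite{HS}, and their existence is preserved by extensions~\cite{GS} and by graph products~\cite{HM}. The systems for closed hyperbolic 3-manifolds come from virtual fibring~\cite{HS,Agol}. This approach cannot reach all hyperbolic groups, some of which have property~(T).

This article settles the hyperbolic case, and treats graphs of hyperbolic groups by the same argument. Hermiller, Holt, Rees and Susse~\cite{HHRS} build automatic structures for graphs of groups out of automatic coset systems. Their normal forms are maintained by passing edge group elements from one syllable to the next, and conditions of limited crossover and stability keep those elements short. We pass edge group elements along in a similar way, but need neither condition. The closest earlier work on rewriting is that of Gray and Linton~\cite{GL}. They treat graphs of free groups, with applications in which a free factor sometimes has to be added. Here the vertex groups are arbitrary hyperbolic groups.

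The obstacle is one of memory. A word acceptor carries its state along a word, whereas a rewriting rule sees only a bounded subword. We cannot simply write the state into the letters. Every subword of an irreducible word is irreducible, so distinct irreducible letters have to represent distinct group elements. Instead we store the state in the group itself. At a vertex $c$ of a shortlex geodesic starting at $x$, we find an element close to $c$ from which the neighbourhood of $c$ looks exactly as it does from $x$. We call this element a \emph{virtual root}. Our normal forms take long steps from one virtual root to the next, so each step has the information it needs about all earlier steps.

The finiteness of the set of such local views is Cannon's idea~\cite{Cannon}, and Coornaert and Papadopoulos used local views of distance functions to build subshifts of finite type~\cite{CP}. What is new here is the use of virtual roots as the vertices of a normal form, together with the proof that the resulting rules terminate.

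Section~\ref{sec:basic} fixes notation and introduces virtual roots. Section~\ref{sec:paths} contains the main argument. We attach a weight to a path, and show that rewriting never increases it (Lemma~\ref{lem:weight}). An infinite derivation would therefore contain a cycle, and Proposition~\ref{prop:rigid} rules this out. The same proposition shows that irreducible words are unique. In Section~\ref{sec:rules} we write down the rules and prove the main theorems. Section~\ref{sec:apps} gives applications, and says what is left open.

\subsection{Statement of main results}

Complete rewriting systems are defined in Section~\ref{subsec:rs}.

\begin{theoremA}\label{thm:hyp}
Every word hyperbolic group has a finite complete rewriting system. It can be chosen so that every left hand side has length $2$ and every right hand side has length at most $3$.
\end{theoremA}

\begin{theoremA}\label{thm:hnn}
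Let $G$ be a word hyperbolic group, and let $\phi_i\colon H_i\to H_i'$, for $1\le i\le r$, be isomorphisms between quasiconvex subgroups of $G$. Then the HNN extension
\[
G^*=\langle G,t_1,\ldots,t_r \mid ht_i=t_i\phi_i(h) \text{ for all } h\in H_i,\ 1\le i\le r\rangle
\]
has a finite complete rewriting system in which every left hand side has length~$2$.
\end{theoremA}

\begin{corollaryA}\label{cor:gog}
Let $\GG$ be a graph of word hyperbolic groups over a finite connected graph with $n$ vertices. Suppose that each edge group is quasiconvex in its adjacent vertex groups. Then $\pi_1(\GG)*F_{n-1}$ has a finite complete rewriting system, where $F_{n-1}$ is free of rank $n-1$.
\end{corollaryA}

\section{Rewriting systems and virtual roots}\label{sec:basic}

\subsection{Notation}\label{subsec:notation}

Let $G$ be a hyperbolic group, and fix a finite, totally ordered generating set that is closed under inversion. Let $d$ be the word metric, put $|g|=d(1,g)$, and write
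\[
(x|y)_w=\tfrac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr).
\]
Note that $(x|y)_w+(w|y)_x=d(w,x)$. Fix an integer $\delta\ge1$ such that
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\qquad\text{for all } w,x,y,z\in G.
\end{equation}
Background on hyperbolic groups can be found in~\cite{BH}.

The \emph{shortlex geodesic} from $x$ to $y$ is the path from $x$ labelled by the shortlex least word for $x^{-1}y$. We write $y<_x z$ if the shortlex least word for $x^{-1}y$ precedes the one for $x^{-1}z$. This is a well-ordering of $G$, which compares distances from $x$ first.

Fix a finite set $\HH$ of quasiconvex subgroups of $G$ that contains the trivial subgroup. A \emph{target} is a left coset of a member of $\HH$. We identify an element $g$ with the target $\{g\}$. The distance from $w$ to a geodesic between $b$ and $b'$ exceeds $(b|b')_w$ by a bounded amount. So, by quasiconvexity, there is an integer $\kappa\ge0$ such that
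\begin{equation}\label{eq:qc}
d(w,C)\le (b|b')_w+\kappa
\end{equation}
for every target $C$, all $b,b'\in C$ and all $w\in G$.

Let $\pi_x(C)$ be the $<_x$-least element of $C$. It is a point of $C$ nearest to $x$. Taking $w=x$ and $b'=\pi_x(C)$ in~\eqref{eq:qc} gives
\begin{equation}\label{eq:proj}
d(\pi_x(C),b)\le d(x,b)-d(x,C)+2\kappa\qquad\text{for all } b\in C.
\end{equation}

\subsection{Complete rewriting systems}\label{subsec:rs}

A \emph{rewriting system} over an alphabet $A$ is a set $\RR$ of rules $u\to v$, with $u,v\in A^*$. Applying the rule $u\to v$ replaces a subword $u$ by $v$. A word is \emph{irreducible} if no rule applies to it. The system is \emph{terminating} if there is no infinite sequence of applications of rules.

The system is \emph{complete} if it is terminating and each class of the congruence generated by $\RR$ contains exactly one irreducible word. A group \emph{has a finite complete rewriting system} if it is presented as a monoid by a complete system in which $A$ and $\RR$ are finite.

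\begin{lemma}\label{lem:criterion}
Let $A^*\to\Gamma$ be a homomorphism onto a group, and let $\RR$ be a terminating system whose rules hold in $\Gamma$. If distinct irreducible words represent distinct elements of $\Gamma$, then $\RR$ is complete and presents $\Gamma$.
\end{lemma}

\begin{proof}
Every word rewrites to an irreducible word with the same image. So two words with the same image rewrite to the same irreducible word. Hence the congruence classes are the fibres of the homomorphism, and each contains exactly one irreducible word.
\end{proof}

\subsection{Germs and virtual roots}\label{subsec:germs}

\begin{definition}\label{def:germ}
Let $B$ be the ball of radius $8\delta$ about $1$. The \emph{germ of $x$ at $c$} consists of
\begin{itemize}
\item[(i)] the function on $B$ given by $b\mapsto d(x,cb)-d(x,c)$, and
\item[(ii)] the ordering of $B$ in which $b$ precedes $b'$ when $cb<_x cb'$.
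\end{itemize}
\end{definition}

There are finitely many germs, and the germ of $gx$ at $gc$ equals the germ of $x$ at $c$. For each germ $\theta$ that occurs, choose $r_\theta\in G$ whose germ at $1$ is $\theta$. Let $R$ be the maximum of the lengths $|r_\theta|$.

\begin{definition}
If $x$ has germ $\theta$ at $c$, then the \emph{virtual root of $x$ at $c$} is the element $cr_\theta$.
\end{definition}

So the virtual root lies within distance $R$ of $c$, and has the same germ at $c$ as $x$ has. The next lemma, a variant of Cannon's argument~\cite{Cannon}, says that it can stand in for $x$ everywhere beyond $c$.

\begin{lemma}\label{lem:shadow}
Suppose that $x$ and $x'$ have the same germ at $c$, and that $d(x,c)\ge8\delta$. Let
\[
S=\{w\in G : (x|w)_c\le2\delta \text{ and } d(c,w)\ge6\delta\}.
\]
Then
\begin{itemize}
\item[(i)] $d(x,w)-d(x,c)=d(x',w)-d(x',c)$ for all $w\in S$;
\item[(ii)] for $w\in S$, the shortlex geodesics from $x$ and from $x'$ to $w$ share their last $d(x,w)-d(x,c)$ edges;
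\item[(iii)] the orderings $<_x$ and $<_{x'}$ agree on $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_0$ be the vertex at distance $8\delta$ from $c$ on a geodesic from $c$ to $x$. Since the germs agree, $d(x',z_0)=d(x',c)-8\delta$. Hence $(x|x')_c\ge8\delta$, and~\eqref{eq:hyp} gives $(x'|w)_c\le3\delta$ for all $w\in S$.

Let $y$ be either $x$ or $x'$, and put
\[
\Sigma=\{z\in cB : d(y,z)=d(y,c)\}.
\]
The set $\Sigma$ and the restriction of $<_y$ to it are the same for both choices of $y$.

Let $w\in S$. Since $(y|w)_c\le3\delta$ and $d(c,w)\ge6\delta$, we have $d(y,w)\ge d(y,c)$. On any geodesic from $y$ to $w$, let $z$ be the vertex with $d(y,z)=d(y,c)$. Then $(z|w)_y=d(y,c)$ and $(w|c)_y\ge d(y,c)-3\delta$. So $(z|c)_y\ge d(y,c)-4\delta$, which says that $d(z,c)\le8\delta$. Thus every geodesic from $y$ to $w$ meets $\Sigma$, and
\[
d(y,w)=d(y,c)+d(\Sigma,w).
\]
This proves (i).

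Among the points of $\Sigma$ nearest to $w$, let $z(w)$ be the $<_y$-least. The shortlex geodesic from $y$ to $w$ passes through $z(w)$, and then follows the shortlex geodesic from $z(w)$ to $w$. This proves (ii).

Two elements of $S$ are compared in $<_y$ first by their distances from $\Sigma$, then by their points $z(w)$, and then by the labels of their shortlex geodesics from $z(w)$. None of these comparisons depends on the choice of $y$, which proves (iii).
\end{proof}

\section{Rewriting paths}\label{sec:paths}

\subsection{Normal paths and elementary moves}\label{subsec:moves}

Put
\[
K=10(R+\kappa+\delta),\qquad L=40K,\qquad T=60K.
\]

\begin{definition}\label{def:marker}
Suppose that $d(x,y)>T$. The \emph{checkpoint} of $(x,y)$ is the vertex $c$ at distance $L$ from $y$ on the shortlex geodesic from $x$ to $y$. We define $P_x(y)$ to be the virtual root of $x$ at $c$. For a target $C$ with $d(x,C)>T$, we put $P_x(C)=P_x(\pi_x(C))$.
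\end{definition}

These definitions are equivariant under left multiplication. We have $d(x,c)>20K$ and $d(c,P_x(y))\le R$, so
\begin{equation}\label{eq:step}
d(P_x(y),y)\le T\qquad\text{and}\qquad 19K<d(x,P_x(y))\le d(x,y)-39K.
\end{equation}

From now on, a \emph{path} is a sequence
\[
\bx=(x_0,x_1,\ldots,x_n;C),
\]
where $n\ge0$, each $x_i$ is in $G$, and $C$ is a target. Its \emph{entries} are $x_0,\ldots,x_n$ and $C$, and its \emph{interior terms} are $x_1,\ldots,x_n$. The path is \emph{admissible} if $0<d(x_{i-1},x_i)\le T$ for $1\le i\le n$, and $d(x_n,C)\le T$.

There are two kinds of \emph{elementary move}.
\begin{itemize}
\item A \emph{deletion} removes an interior term.
\item An \emph{insertion} places $P_u(v)$ between consecutive entries $u,v$ with $d(u,v)>T$. We call $u$ and $v$ the left and right \emph{parents} of the new term.
\end{itemize}
Neither move changes $x_0$ or $C$.

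\begin{definition}\label{def:normal}
Given $p\in G$ and a target $C$, put $z_0=\pi_p(C)$. Put $z_{j+1}=P_p(z_j)$ for as long as $d(p,z_j)>T$. By~\eqref{eq:step} this process stops, say at $z_k$. The \emph{normal path} from $p$ to $C$ is
\[
N(p,C)=(p,z_k,\ldots,z_1;C).
\]
\end{definition}

The normal path is admissible, and it is obtained from $(p;C)$ by $k$ insertions.

\subsection{The weight of a path}\label{subsec:weight}

Rewriting can increase both the number of terms of a path and its length, so we need a more robust measure of size. For entries $\alpha$ and $\beta$, put
\[
\psi(\alpha,\beta)=\max\{d(\alpha,\beta)-K,\,1\}.
\]
A \emph{chain} in a path is a subsequence of its entries that includes the first and the last. The \emph{weight} of a chain is the sum of $\psi$ over its pairs of consecutive members. The weight of a path is the greatest weight of a chain in it.

\begin{lemma}\label{lem:weight}
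Let $\bx'$ be obtained from $\bx$ by inserting a term $m$. For every chain in $\bx'$ that contains $m$, there is a chain in $\bx$ of strictly greater weight.
\end{lemma}

\begin{proof}
Let $u$ and $v$ be the parents of $m$, and put $\hat v=\pi_u(v)$. (So $\hat v=v$ unless $v$ is the last entry.) Let $c$ be the checkpoint of $(u,\hat v)$. Then
\[
(u|\hat v)_c=0,\qquad d(c,u)>20K,\qquad d(c,\hat v)=d(c,v)=L,\qquad d(c,m)\le R.
\]
Let $\alpha$ and $\beta$ be the members of the chain just before and just after $m$. We regard $\beta$ as a target. Call $\alpha$ \emph{left} if $(\alpha|u)_c>2K$. Call $\beta$ \emph{right} if $(b|\hat v)_c>2K$ for all $b\in\beta$. We make four observations.

(a) \emph{If $\alpha$ is not left, then $\alpha$ is strictly earlier than $u$, and $\psi(\alpha,u)\ge\psi(\alpha,m)+10K$.} Indeed, $u$ itself is left, and
\[
d(\alpha,u)\ge d(\alpha,c)+d(c,u)-4K\ge d(\alpha,m)+15K.
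\]

(b) \emph{If $\alpha$ is left, then $\psi(\alpha,\hat v)\ge\psi(\alpha,m)+10K$.} Here~\eqref{eq:hyp} gives $(\alpha|\hat v)_c\le\delta$. So $d(\alpha,\hat v)\ge d(\alpha,m)+L-R-2\delta$.

(c) \emph{If $\beta$ is right, then $\psi(u,\beta)\ge\psi(m,\beta)$.} For each $b\in\beta$, inequality~\eqref{eq:hyp} gives $(u|b)_c\le\delta$. So $d(u,b)\ge d(u,c)+d(c,b)-2\delta\ge d(m,b)$.

(d) \emph{If $\beta$ is not right, then $\beta$ is strictly later than $v$, and $\psi(v,\beta)\ge\psi(m,\beta)-2K$.} By~\eqref{eq:qc}, we have $(b|\hat v)_c\ge L-\kappa$ for all $b\in v$. So $v$ itself is right. Thus $\beta$ is later than $v$, and $v=\hat v$ is a group element.

If $d(c,\beta)\le2K+\kappa+\delta$, then $\psi(m,\beta)\le2K$ and the claim is clear. Otherwise, choose $b_0\in\beta$ with $(b_0|v)_c\le2K$. For every $b\in\beta$ we have $(b_0|b)_c>2K+\delta$ by~\eqref{eq:qc}, and hence $(b|v)_c\le2K+\delta$ by~\eqref{eq:hyp}. Therefore
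\[
d(v,b)\ge L+d(c,b)-4K-2\delta\ge d(m,b),
\]
which proves (d).

We now modify the chain, in one of four ways.

{\bf Case (1):} $\alpha$ is not left and $\beta$ is right. Replace $m$ by $u$. The weight increases, by (a) and (c).

{\bf Case (2):} $\alpha$ is left and $\beta$ is not right. Replace $m$ by $v$. The weight increases, by (b) and (d).

{\bf Case (3):} $\alpha$ is not left and $\beta$ is not right. Replace $m$ by the pair $u,v$. The weight increases, by (a) and (d).

{\bf Case (4):} $\alpha$ is left and $\beta$ is right. Omit $m$. Both $d(\alpha,c)$ and $d(c,\beta)$ exceed $2K$, so
\[
\psi(\alpha,m)+\psi(m,\beta)=d(\alpha,m)+d(m,\beta)-2K.
\]
For each $b\in\beta$, two applications of~\eqref{eq:hyp} give
\[
0=(u|\hat v)_c\ge\min\{(u|\alpha)_c,(\alpha|b)_c,(b|\hat v)_c\}-2\delta,
\]
so $(\alpha|b)_c\le2\delta$. Hence
\[
\psi(\alpha,\beta)\ge d(\alpha,m)+d(m,\beta)-2R-4\delta-K.
\]
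Since $K>2R+4\delta$, the weight increases.
\end{proof}

\begin{corollary}\label{cor:finite}
Only finitely many paths can be obtained from a given path by elementary moves.
\end{corollary}

\begin{proof}
A deletion cannot increase the weight of a path. By Lemma~\ref{lem:weight}, neither can an insertion. A path $(x_0,\ldots,x_n;C)$ of weight at most $W$ has $n<W$, and $d(x_0,x_i)\le W+K$ for all $i$.
\end{proof}

\subsection{Rigidity of recurrent paths}\label{subsec:rigid}

A \emph{history} is a sequence of paths $\ldots,\bx^{-2},\bx^{-1},\bx^{0}$ that takes finitely many values, and in which each path is equal to its predecessor or is obtained from it by an elementary move. We follow individual terms through the moves. The history is \emph{renewing} if every interior term of every path in it was inserted at some step.

\begin{proposition}\label{prop:rigid}
Consider a renewing history of paths with first entry $p$ and last entry $C$. Then
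\begin{itemize}
\item[(i)] every interior term $m$ satisfies $\pi_m(C)=\pi_p(C)$;
\item[(ii)] every admissible path in the history is equal to $N(p,C)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $q=\pi_p(C)$, and call $h(x)=d(p,x)$ the \emph{height} of $x$. If no interior terms occur then the result is clear, so assume that some do.

{\bf Step 1: the paths are nearly geodesic.}
Choose a chain of greatest weight among all chains in all paths of the history. Suppose that it contains interior terms, and let $m$ be the one that was inserted last. The whole chain was present just after that insertion. Lemma~\ref{lem:weight} then gives a heavier chain in the preceding path, which is a contradiction.

So no chain has weight greater than $\psi(p,C)$. In particular $\psi(p,C)\ge2$, and hence $\psi(p,C)=h(q)-K$.

Let $x$ be an interior term, and let $y$ be a later interior term of the same path. The chains $(p,x;C)$ and $(p,x,y;C)$ give
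\[
h(x)+d(x,C)\le h(q)+K,\qquad h(x)+d(x,y)+d(y,C)\le h(q)+2K.
\]
Since $h(q)\le h(y)+d(y,C)$, we obtain
\begin{equation}\label{eq:mono}
h(q)\ge h(x)+d(x,C)-K,\qquad h(y)\ge h(x)+d(x,y)-2K.
\end{equation}
The first of these shows that $h(\pi_x(C))\le h(q)+K$. So~\eqref{eq:proj} gives
\begin{equation}\label{eq:near}
d(\pi_x(C),q)\le2K.
\end{equation}
It follows that $h(x)+d(x,q)\le h(q)+3K$, and so
\begin{equation}\label{eq:straight}
(x|q)_p\ge h(x)-2K.
\end{equation}
This last inequality also holds for $x=q$.

{\bf Step 2: every interior term is a virtual root of $p$.}
Let $m$ be an interior term with right parent $v$. Put $v^*=v$ if $v$ is an interior term, and $v^*=q$ if $v$ is the last entry. Call $m$ \emph{sound} if $h(v^*)>T$ and $m=P_p(v^*)$.

Suppose that $m$ is sound, and let $c$ be the checkpoint of $(p,v^*)$. Then $p$ and $m$ have the same germ at $c$, and $h(c)>20K$. Let $S$ be the set given by Lemma~\ref{lem:shadow} for $x=p$ and $x'=m$. We claim that
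\begin{equation}\label{eq:inS}
(w|q)_p\ge h(c)+6\delta\quad\Longrightarrow\quad w\in S.
\end{equation}
We have $(v^*|c)_p=h(c)$, and by~\eqref{eq:straight},
\[
h(q)\ge(v^*|q)_p\ge h(c)+38K.
\]
So for $w$ as in~\eqref{eq:inS}, two applications of~\eqref{eq:hyp} give $(w|c)_p\ge h(c)-2\delta$. That is, $(p|w)_c\le2\delta$. Also $d(c,w)\ge h(w)-h(c)\ge6\delta$. This proves the claim.

By~\eqref{eq:near} and~\eqref{eq:inS}, both $q$ and $\pi_m(C)$ lie in $S$. The orderings $<_p$ and $<_m$ agree on $S$, so $\pi_m(C)=q$. Thus (i) holds for sound terms.

We now prove, by induction on height, that every interior term $m$ is sound. Let $u$ and $v$ be its parents. If $u$ is the first entry, then $m$ is sound by definition. Otherwise $u$ is an interior term, and $h(u)<h(m)$ by~\eqref{eq:step} and~\eqref{eq:mono}. So $u$ is sound. Let $c$ and $S$ now denote the checkpoint and the set associated with $u$.

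Since $\pi_u(C)=q$, we have $d(u,v^*)>T$ and $m=P_u(v^*)$. By~\eqref{eq:mono},
\[
h(v^*)\ge h(u)+T-2K\ge h(c)+57K.
\]
In particular $h(v^*)>T$. Let $c'$ be the checkpoint of $(p,v^*)$, so that $h(c')\ge h(c)+17K$. By~\eqref{eq:hyp} and~\eqref{eq:straight},
\[
(c'|q)_p\ge\min\{h(c'),\,h(v^*)-2K\}-\delta=h(c')-\delta.
\]
Hence~\eqref{eq:inS} shows that $S$ contains $v^*$ and the whole ball $c'B$.

Since $h(v^*)-h(c)>L$, Lemma~\ref{lem:shadow}(ii) shows that $c'$ is also the checkpoint of $(u,v^*)$. By parts (i) and (iii) of that lemma, $p$ and $u$ have the same germ at $c'$. Therefore $m=P_u(v^*)=P_p(v^*)$. This completes the induction, and proves (i).

{\bf Step 3: admissible paths are normal.}
Let $z_0=q,z_1,\ldots,z_k$ be as in Definition~\ref{def:normal}. Each interior term is $P_p(v^*)$, where $v^*$ has greater height and is either $q$ or another interior term. Only finitely many heights occur. So, by downward induction on height, each interior term is one of $z_1,\ldots,z_k$.

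Let $(p,x_1,\ldots,x_n;C)$ be an admissible path in the history, and put $x_{n+1}=z_0$. The heights of distinct $z_j$ differ by at least $39K$. So~\eqref{eq:mono} shows that $x_1,\ldots,x_{n+1}$ is a subsequence of $z_k,\ldots,z_0$.

By admissibility, $h(x_1)\le T$, which forces $x_1=z_k$. Also $h(x_{i+1})-h(x_i)\le T<78K$ for $1\le i\le n$, so no $z_j$ is skipped. This proves (ii).
\end{proof}

The proposition has two consequences. The first will give termination, and the second will give uniqueness of irreducible words.

\begin{corollary}\label{cor:term}
There is no infinite sequence of admissible paths in which each path differs from its predecessor and is obtained from it by finitely many elementary moves.
\end{corollary}

\begin{proof}
Suppose that there is such a sequence. By Corollary~\ref{cor:finite}, some path occurs twice in it. So there is a cycle of elementary moves that passes through two different admissible paths. Repeating this cycle indefinitely into the past gives a history.

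Call an entry \emph{old} if it was never inserted. The first and last entries are old. Each old entry is present at all sufficiently early times, so there are only finitely many of them. After discarding a final segment of the history, we may assume that all of them are present throughout.

Cut each path at its old entries. The parts lying between two consecutive old entries $p'$ and $C'$ form a renewing history. Whenever the whole path is admissible, so is this part, and then it equals $N(p',C')$ by Proposition~\ref{prop:rigid}. So all admissible paths in the history are equal, which is a contradiction.
\end{proof}

\begin{corollary}\label{cor:local}
Let $\bx=(x_0,\ldots,x_n;C)$ be an admissible path, and put $x_{n+1}=C$. Suppose that
\[
N(x_{i-1},x_{i+1})=(x_{i-1},x_i;x_{i+1})\qquad\text{for } 1\le i\le n.
\]
Then $\bx=N(x_0,C)$ and $\pi_{x_n}(C)=\pi_{x_0}(C)$.
\end{corollary}

\begin{proof}
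The hypothesis implies that each interior term can be deleted and then restored by an insertion. Doing this to $x_1,\ldots,x_n$ in turn, repeatedly, gives a renewing history that contains $\bx$. Now apply Proposition~\ref{prop:rigid}.
\end{proof}

\section{Rewriting systems for hyperbolic groups and their HNN extensions}\label{sec:rules}

Let $G^*$ be as in Theorem~\ref{thm:hnn}. We allow $r=0$, in which case $G^*=G$.

\subsection{The alphabet and the rules}

Let $\TT=\{t_1^{\pm1},\ldots,t_r^{\pm1}\}$. Put $H_t=H_i$ and $\phi_t=\phi_i$ if $t=t_i$. Put $H_t=H_i'$ and $\phi_t=\phi_i^{-1}$ if $t=t_i^{-1}$. Then $ht=t\phi_t(h)$ for all $t\in\TT$ and $h\in H_t$. We take $\HH$ to consist of the subgroups $H_t$ and the trivial subgroup.

The alphabet has two kinds of letter.
\begin{itemize}
\item There is a \emph{vertex letter} $a$ for each $a\in G$ with $0<|a|\le T$.
\item There is an \emph{edge letter} $[a,t]$, representing $at$, for each $t\in\TT$ and each $a\in G$ with $|a|\le T$ and $a=\pi_1(aH_t)$. In particular, $[1,t]$ is a letter.
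\end{itemize}
These finitely many letters generate $G^*$ as a monoid.

Cutting a word after each edge letter divides it into \emph{syllables}. The last syllable is a word in vertex letters, possibly empty. Each other syllable has the form $a_1\cdots a_n[a,t]$, with $n\ge0$.

We associate an admissible path with each syllable. Write $x_i$ for the element $a_1\cdots a_i$ of $G$, so that $x_0=1$.
\begin{itemize}
\item The syllable $a_1\cdots a_n$, with $n\ge1$, has the path $(x_0,\ldots,x_{n-1};\{x_n\})$. The empty syllable has the path $(1;\{1\})$.
\item The syllable $a_1\cdots a_n[a,t]$ has the path $(x_0,\ldots,x_n;C)$, where $C=x_naH_t$. Note that $x_na=\pi_{x_n}(C)$.
\end{itemize}
A syllable is determined by its path, once we know which $t$, if any, it ends with.

For $g\in G$, let $w(g)$ be the word in vertex letters whose path is $N(1,\{g\})$. For a left coset $C$ of $H_t$, let $w_t(C)$ be the syllable that ends with a letter $[\,\cdot\,,t]$ and has path $N(1,C)$. It represents $gt$ for some $g\in C$.

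\begin{definition}\label{def:rules}
The system $\RR$ consists of the following rules.
\begin{itemize}
\item[(R1)] $a\,b\to w(ab)$, for all vertex letters $a,b$ such that $w(ab)$ is not the two-letter word $a\,b$.
\item[(R2)] $b\,[a,t]\to w_t(C)\,w(\phi_t(h))$, for each vertex letter $b$ and edge letter $[a,t]$ such that $w_t(C)$ is not the word $b\,[a,t]$. Here $C=baH_t$, the word $w_t(C)$ represents $gt$, and $h=g^{-1}ba\in H_t$.
\item[(R3)] $[a,t]\,[1,t^{-1}]\to w(a)$, for each edge letter $[a,t]$.
\end{itemize}
\end{definition}

There are finitely many rules, each has a left hand side of length $2$, and each holds in $G^*$.

\subsection{Proving Theorems~\ref{thm:hyp} and~\ref{thm:hnn}}

\begin{proof}[Proof of Theorem~\ref{thm:hnn}]
We verify the hypotheses of Lemma~\ref{lem:criterion}.

{\bf Termination.}
An application of (R1) or (R2) takes place in one syllable, and changes the path of that syllable. It deletes one interior term, and then joins the two neighbouring entries by their normal path, using insertions. (If $ab=1$ in (R1), then the repeated term that results is deleted as well, unless the syllable has become empty.) So the new path is obtained from the old one by elementary moves. Rule (R2) may also add vertex letters to the start of the next syllable. No other syllable is affected.

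Suppose that there is an infinite sequence of applications of rules. Rule (R3) reduces the number of edge letters, and the other rules preserve it. So we may assume that only (R1) and (R2) are used, and hence that the number of syllables is constant.

Consider the leftmost syllable in which infinitely many applications take place. From some point on, nothing happens in the syllables before it, and so it receives no further letters from them. Its successive paths then contradict Corollary~\ref{cor:term}.

{\bf Uniqueness.}
Consider an irreducible word. Neither (R1) nor (R2) applies to it, so the path of each syllable satisfies the hypothesis of Corollary~\ref{cor:local}. Hence the word has the form
\[
w_{s_1}(C_1)\cdots w_{s_k}(C_k)\,w(g),
\]
where $s_j\in\TT$, each $C_j$ is a left coset of $H_{s_j}$, and $g\in G$. By the last assertion of Corollary~\ref{cor:local}, the word represents
\[
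g_1s_1\cdots g_ks_k\,g,\qquad\text{where } g_j=\pi_1(C_j).
\]
If $g_{j+1}=1$, then $w_{s_{j+1}}(C_{j+1})$ is the single letter $[1,s_{j+1}]$. Since (R3) does not apply, we then have $s_{j+1}\ne s_j^{-1}$.

The elements $\pi_1(C)$ form a left transversal for each $H_t$, and this transversal contains $1$. So the displayed product is the standard normal form in an HNN extension, which is unique~\cite[Section IV.2]{LS}. The element of $G^*$ therefore determines $k$, the $s_j$, the $C_j$ and $g$. Hence it determines the word.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Take $r=0$, so that the only rules are those of type (R1). For vertex letters $a$ and $b$ we have $|ab|\le120K$. By~\eqref{eq:step}, each step in Definition~\ref{def:normal} reduces the distance from $1$ by at least $39K$, so the process stops after at most two steps. Hence $w(ab)$ has length at most $3$.
\end{proof}

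\section{Graphs of groups and further examples}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:gog}]
Let $G$ be the free product of the vertex groups of $\GG$. Then $G$ is hyperbolic, and a quasiconvex subgroup of a vertex group is quasiconvex in $G$. Form the HNN extension $G^*$ with one stable letter for each unoriented edge, identifying the two images of its edge group. By Theorem~\ref{thm:hnn}, the group $G^*$ has a finite complete rewriting system.

Now $G^*$ is the fundamental group of the space obtained from a graph of spaces for $\GG$ by identifying the base points of its $n$ vertex spaces. Hence $G^*\cong\pi_1(\GG)*F_{n-1}$.
\end{proof}

\begin{corollary}\label{cor:examples}
Each of the following has a finite complete rewriting system:
\begin{itemize}
\item[(i)] the fundamental group of a closed negatively curved manifold of any dimension;
\item[(ii)] a group with a finite $C'(1/6)$ presentation;
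\item[(iii)] a finitely generated one-relator group with torsion;
\item[(iv)] a group with a finite subnormal series whose factors are hyperbolic.
\end{itemize}
\end{corollary}

\begin{proof}
The groups in (i)--(iii) are hyperbolic; see~\cite{BH,LS}. For (iv), we also use closure under extensions~\cite{GS}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:hyp} makes no use of finite quotients, so it applies to the non-residually finite hyperbolic group of the preprint~\cite{OAI1}. Combined with the main theorem of the preprint~\cite{OAI2}, it gives a finite complete rewriting system for every finitely generated one-relator group that has no Baumslag--Solitar subgroup.
\end{remark}

\begin{example}
Let $G$ be a hyperbolic group, and let $a,b\in G$ have infinite order. Cyclic subgroups of $G$ are quasiconvex, so Theorem~\ref{thm:hnn} applies to
\[
\langle G,t\mid t^{-1}at=b\rangle.
\]
When $b=a^2$, this group contains exponentially distorted elements, and the edge group element passed along a normal form can double in length at each syllable. The crossover and stability hypotheses of~\cite{HHRS} are designed to keep such elements short. Our termination argument needs no such bound, because each syllable is allowed to settle before the next is considered.
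\end{example}

\begin{remark}
We have not removed the free factor from Corollary~\ref{cor:gog}, except when $\GG$ has one vertex or $\pi_1(\GG)$ is hyperbolic. Nor have we answered the question for all automatic groups. Virtual roots exist for the states of any word acceptor, but hyperbolicity is used in two essential ways. In Lemma~\ref{lem:shadow}, it lets a germ of fixed radius control a region wide enough to contain the next virtual root. In Lemma~\ref{lem:weight}, it provides a weight that rewriting cannot increase.
\end{remark}

\end{document}
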